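\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{problem}{Problem}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}_k}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dep}{\operatorname{depth}}
\newcommand{\tmix}{\tau_{\mathrm{mix}}}

\begin{document}

\title[The Fredrickson--Andersen model on regular trees]{Convergence to equilibrium for the Fredrickson--Andersen model on regular trees at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

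\begin{abstract}
In the one-spin facilitated Fredrickson--Andersen model, a vertex may resample its state from the Bernoulli$(q)$ distribution only while it has an infected neighbour. The process is expected to converge to the product measure after a quench, whatever the value of $q$, but published proofs require $q$ to be large. We settle this question on the $k$-regular tree, $k\ge3$: for every $q$ and every positive initial density, convergence holds and is exponentially fast. The same argument shows that the mixing time on a random $k$-regular graph with $n$ vertices has order $\log n$ for every $q$. Two companion predictions fail on trees. For small $q$, a finite infection grows exponentially in mean but abandons every finite set, and there is a continuum of mutually singular, non-reversible stationary measures.
\end{abstract}

\maketitle

\section{Introduction}

Kinetically constrained models were introduced in \cite{FA84} as models of glassy dynamics; see \cite{HT25} for a survey. Their stationary behaviour is now well understood. Much less is known when they are started out of equilibrium, because they are not attractive and their rates can vanish.

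We study the one-spin facilitated model, FA-1f. Fix a connected graph $G=(V,E)$ with degrees at most $\Delta$, fix $0<q<1$, and set $p=1-q$. The state at time $t$ is the set $A_t\subset V$ of \emph{infected} vertices; the other vertices are \emph{healthy}. Every vertex carries a rate one Poisson clock, and every ring is marked `infect' with probability $q$ and `heal' with probability $p$, all independently. A ring at $x$ at time $t$ is \emph{legal} if $x$ has a neighbour in $A_{t-}$. A legal ring sets the state of $x$ according to its mark, and other rings are ignored. The process is reversible with respect to the product measure $\mu=\mu_q$, under which each vertex is infected with probability $q$. The empty set is a fixed point, and it cannot be reached from a nonempty finite set.

The basic questions about the long-time behaviour are the following.

\begin{problem}
Let $G$ be infinite. Which of these statements hold for all $0<q<1$?
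\begin{enumerate}
\item[(a)] If $A_0\sim\mu_{q_0}$ with $q_0>0$, the law of $A_t$ converges to $\mu_q$ exponentially fast.
\item[(b)] If $A_0\neq\emptyset$, the law of $A_t$ converges to $\mu_q$.
\item[(c)] Every stationary measure is a mixture of $\mu_q$ and $\delta_\emptyset$.
\end{enumerate}
\end{problem}

On $\mathbb{Z}^d$ all three are expected to hold; see \cite{BCMRT13} and the conjectures in \cite{MST25}. We decide all three on the $k$-regular tree $\T$, $k\ge 3$. Our main result is that (a) is true. Call a function \emph{local} if it depends on finitely many vertices.

\begin{thm}[Convergence after a quench]\label{ThmQuench}
Fix $k\ge3$ and $0<q<1$. There is $c=c(k,q)>0$ such that the following holds for FA-1f on $\T$. If $A_0\sim\mu_{q_0}$ with $0<q_0\le1$ and $f$ is local, then there is $C=C(k,q,q_0,f)$ with
\[
|\E f(A_t)-\mu_q(f)|\le Ce^{-ct},\qquad t\ge0.
\]
\end{thm}

On a finite graph, FA-1f is irreducible on the nonempty sets, with stationary distribution $\pi=\mu(\,\cdot\mid A\ne\emptyset)$. Let $\tmix$ be the first time at which the law of $A_t$ is within $\frac14$ of $\pi$ in total variation for every $A_0\neq\emptyset$.

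\begin{thm}[Mixing on random regular graphs]\label{ThmMix}
Fix $k\ge3$ and $0<q<1$. There are constants $c,C>0$ such that FA-1f on a uniformly random $k$-regular graph with $n$ vertices satisfies
\[
c\log n\le\tmix\le C\log n
\]
with probability tending to one as $n\to\infty$.
\end{thm}

Statements (b) and (c) are false on $\T$, and (b) fails on every nonamenable graph. For $u:V\to\mathbb{R}$, write $D(u)=\sum_{\{x,y\}\in E}(u(x)-u(y))^2$ and $\|u\|^2=\sum_xu(x)^2$. An infinite graph $G$ is \emph{nonamenable} if
\[
\kappa(G)=\inf\{D(u)/\|u\|^2: u\ne0\text{ finitely supported}\}>0.
\]
For the tree, $\kappa(\T)=k-2\sqrt{k-1}$.

\begin{thm}[Growth and local extinction]\label{ThmWeak}
Let $A_0$ be finite and nonempty.
\begin{enumerate}
\item[(i)] On $\T$, for every $q$ there is $c>0$ with $\E|A_t|\ge ce^{ct}$ for all $t\ge 0$.
\item[(ii)] Let $G$ be nonamenable, $\kappa=\kappa(G)$ and $q\le\kappa/(32\Delta^2)$. For every $x\in V$ there is $C$ with $\P[x\in A_t]\le Ce^{-q\kappa t/8}$ for all $t$. Almost surely, $x\notin A_t$ for all large $t$.
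\end{enumerate}
\end{thm}

\begin{thm}[Non-reversible stationary measures]\label{ThmStat}
If $q\le\kappa(\T)/(32k^2)$, then FA-1f on $\T$ has a continuum of mutually singular stationary measures that are not reversible.
\end{thm}

Throughout, $c$ and $C$ denote positive finite constants that may change from line to line. They may depend on $q$ and on the degree and expansion constants of the graph, but never on $t$ or $n$.

\subsection{Relation to earlier work}
The spectral gap of FA-1f on finite connected graphs is bounded below by a positive constant depending only on $q$ \cite[Theorem 6.4]{CMRT09}. For $q>\frac12$ and graphs of polynomial growth, convergence from $\mu_{q_0}$ was proved in \cite{BCMRT13}. The authors expect the restriction on $q$ to be unnecessary, and they note that their method gives nothing on regular trees. For $q$ close to one, exponential convergence is known on graphs satisfying a subexponential growth condition \cite{MV19} and for general constraints on $\mathbb{Z}^d$ \cite{HT24}. The closest result to Theorem \ref{ThmQuench} is that of De Gaspari \cite{DeG25}, who treats $j$-spin facilitated models on nonamenable graphs when both $q$ and $q_0$ are close to one. Results throughout the ergodic regime on trees were obtained in \cite{CMST10,MT13}, but only for oriented constraints. In the setting of Theorem \ref{ThmMix}, the general bound of \cite{HMT22} is $O(n)$. Logarithmic order is what a conjecture of Aldous, quoted in \cite{PS17}, predicts for these graphs.

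We borrow several ideas. The comparison in Lemma \ref{LemComp} is essentially that of Hartarsky, Martinelli and Toninelli \cite{HMT22}. Following relative entropy along finite approximations of a tree is Shriver's version \cite{Shr20} of Holley's free energy method \cite{Hol71}. The Lyapunov function in Section \ref{SecLow} is built on a weighted form of the corrected number of components of Pillai and Smith \cite{PS17}. Theorems \ref{ThmWeak} and \ref{ThmStat} are analogues of the weak survival phase of the contact process on trees \cite{Pem92,DS95}, and the device of filling some branches and not others comes from \cite{DS95}; the proofs there rely on attractiveness. Non-reversible stationary measures for a reversible dynamics on a tree were found for an Ising model in \cite{LT24}.

The main new ingredient is a drift condition for the number of infections that holds at every $q$ (Proposition \ref{PropDrift}).

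\subsection{Outline of the paper}
Section \ref{SecRoad} describes the argument. Section \ref{SecForm} contains functional inequalities valid on general graphs. In Sections \ref{SecBranch} and \ref{SecOcc} we study the process inside one branch of the tree. Section \ref{SecDrift} derives the drift condition and Theorem \ref{ThmWeak}(i). Theorems \ref{ThmQuench} and \ref{ThmMix} are proved in Section \ref{SecProof}, and Theorems \ref{ThmWeak}(ii) and \ref{ThmStat} in Section \ref{SecLow}. Section \ref{SecConc} lists what remains open.

\section{A Roadmap for the Proofs}\label{SecRoad}

\subsection{Heuristics}
On a graph with good expansion, a healthy region has a boundary comparable to its volume. The constraint should therefore cost only a constant factor, as long as a positive fraction of the vertices is infected. The difficulty is to show that this fraction does not tend to zero. When $q$ is small and $q_0$ is large, most infections heal quickly, and no monotonicity is available to protect the rest.

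For small $q$, an isolated infection behaves like a random walker that jumps at rate of order $q$ and splits at rate of order $q^2$. On a tree, walkers that separate rarely meet again, so a sparse population should multiply. On the other hand, a walker's return probability decays exponentially at rate of order $q$, and branching at rate $q^2$ cannot compensate for this. These two observations explain Theorem \ref{ThmWeak}. At intermediate $q$ there is no such approximation, and we use reversibility instead.

\subsection{Proof sketch}
The proof of Theorem \ref{ThmQuench} has four steps.
\begin{itemize}
\item[\textbf{Step 1.}] On a finite expander, FA-1f satisfies a logarithmic Sobolev inequality up to an error supported on configurations with few infections. See Lemma \ref{LemFunc}.
\item[\textbf{Step 2.}] A branch of the tree meets the rest of the graph in one edge. Whatever happens outside, its law up to time $t$ is at most $e^t$ times the law of a reversible chain. For that chain, holding many infections for a long time and then losing them has a cost that outweighs $e^t$. See Lemmas \ref{LemDom} and \ref{LemFK}.
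\item[\textbf{Step 3.}] A finite infection on $\T$, viewed up to automorphisms, is not positive recurrent. With Step 2, this shows that an infection entering an empty branch has a positive chance to become large. See Proposition \ref{PropGrow}.
\item[\textbf{Step 4.}] In a small subset of a random regular graph, a fixed fraction of the vertices lie next to a deep empty branch. Small sets therefore grow, the density stays bounded below, and Step 1 applies. See Proposition \ref{PropDrift}.
\end{itemize}

We use the standard finite speed of propagation in the following form. A \emph{chain} of length $r$ in $[0,T]$ is a self-avoiding path $(x_0,\dots,x_r)$ such that $x_1,\dots,x_r$ ring at increasing times in $[0,T]$. Infection travels only along chains, and so do discrepancies between two copies run with the same clocks. If degrees are at most $k$, the probability that a chain of length $r$ starts at a given vertex is at most
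\begin{equation}\label{EqSpeed}
\theta(r,T)=(kT)^r/r!.
\end{equation}
The same bound holds for chains ending at a given vertex. Comparison with a Yule process shows that a finite infection does not explode, and that $\E|A_t|\le e^{kt}|A_0|$.

\section{General Bounds for the Dirichlet Form}\label{SecForm}

Set $\lambda=q/p$. Besides $\mu$, the process is reversible with respect to the measure $m(A)=\lambda^{|A|}$ on finite sets. Let $c_x(A)$ be the indicator that $x$ has a neighbour in $A$, and let $\nabla_xg(A)=g(A\cup\{x\})-g(A)$. For $\omega\in\{\mu,m\}$, the Dirichlet form is
\[
\cE_\omega(g)=q\int\sum_xc_x(A)\,(\nabla_xg(A))^2\,\omega(dA).
\]
We take $g$ local when $\omega=\mu$ and finitely supported when $\omega=m$. Define $g_A:V\to\mathbb{R}$ by $g_A(x)=g(A\cup\{x\})$.

\begin{lemma}[Comparison with one particle]\label{LemComp}
We have $\int D(g_A)\,\omega(dA)\le2\Delta q^{-2}\,\cE_\omega(g)$.
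\end{lemma}

\begin{proof}
An edge inside $A$ contributes nothing to $D(g_A)$. An edge $\{x,y\}$ with $x\in A$ and $y\notin A$ contributes $(\nabla_yg(A))^2$. In this case $c_y(A)=1$, so these edges contribute at most $\Delta q^{-1}\cE_\omega(g)$ to the integral. An edge with $x,y\notin A$ contributes at most
\[
2\big(\nabla_yg(A\cup\{x\})\big)^2+2\big(\nabla_xg(A\cup\{y\})\big)^2.
\]
The substitution $B=A\cup\{x\}$ multiplies $\omega$ by $\lambda$. Given $B$ and $y$, there are at most $\Delta c_y(B)$ choices of $x$. So these edges contribute at most $2\Delta(\lambda q)^{-1}\cE_\omega(g)$. Finally, $1+2/\lambda\le2/q$.
\end{proof}

Write $\Ent_\mu(f)=\mu(f\log f)-\mu(f)\log\mu(f)$.

\begin{lemma}[Functional inequalities]\label{LemFunc}
\leavevmode
\begin{enumerate}
\item[(i)] If $G$ is nonamenable and $c_0=\kappa(G)q^2/(2\Delta)$, then $c_0\sum_Am(A)|A|g(A)^2\le\cE_m(g)$.
\item[(ii)] If $G$ is nonamenable, then $\Ent_\mu(g^2)\le C\cE_\mu(g)$.
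\item[(iii)] Let $G$ have $n$ vertices, and let its graph Laplacian have spectral gap at least $\kappa_1>0$. Then for all $0<\delta<1$,
\[
\Ent_\mu(g^2)\le C\delta^{-1}\cE_\mu(g)+Cn\,\mu\big(g^2\mathbf{1}_{|A|<\delta n+1}\big),
\]
where $C$ does not depend on $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $g_A$ is finitely supported and equals $g(A)$ on $A$. Hence $|A|g(A)^2\le\|g_A\|^2\le D(g_A)/\kappa(G)$. Apply Lemma \ref{LemComp}.

(ii) Let $u_A=g_A-g(A)$. The logarithmic Sobolev inequality for the product measure \cite{DSC96} reads
\begin{equation}\label{EqProd}
\Ent_\mu(g^2)\le C\int\|u_A\|^2\,\mu(dA).
\end{equation}
Since $g$ is local, $u_A$ is finitely supported, and so $\|u_A\|^2\le D(g_A)/\kappa(G)$. Apply Lemma \ref{LemComp}.

(iii) Let $\bar u$ be the average of $u_A$. As $u_A$ vanishes on $A$, Cauchy--Schwarz gives $n\bar u^2\le(1-|A|/n)\|u_A\|^2$. Thus, when $|A|\ge\delta n$,
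\[
\delta\|u_A\|^2\le\|u_A-\bar u\|^2\le D(g_A)/\kappa_1.
\]
By Lemma \ref{LemComp}, these sets contribute at most $C\delta^{-1}\cE_\mu(g)$ to \eqref{EqProd}. When $|A|<\delta n$, use $u_A(x)^2\le2g(A)^2+2g(A\cup\{x\})^2$ for $x\notin A$, and substitute $B=A\cup\{x\}$ in the second term.
\end{proof}

\section{Comparing a Branch with a Reversible Chain}\label{SecBranch}

A \emph{branch} $S$ is a connected component of $\T\setminus\{x\}$ for some vertex $x$. Its \emph{root} $o$ is the neighbour of $x$ in $S$. The depth of $y\in S$ is its distance to $o$. For finite $A\subset S$, let $\dep(A)$ be the largest depth of a point of $A$, with $\dep(\emptyset)=0$. Every finite $W\subset S$ has at least $(k-2)|W|$ boundary edges in $S$, so $S$ is nonamenable by Cheeger's inequality. From now on, $c_0$ is the constant of Lemma \ref{LemFunc}(i) for the graph $S$.

\begin{defn}[Driven process]
Let $(\mathcal{F}_t)$ be a filtration to which the marked clocks of $S$ are adapted, and such that the rings after time $t$ are independent of $\mathcal{F}_t$. Let $(\xi_t)$ be an adapted c\`adl\`ag process with values in $\{0,1\}$. A \emph{driven process} starts from an $\mathcal{F}_0$-measurable subset of $S$ and evolves as FA-1f on $S$, except that a ring at $o$ is also legal when $\xi_{t-}=1$. The \emph{open process} $A^\circ$ is the case $\xi\equiv1$.
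\end{defn}

The restriction of FA-1f on $\T$ to a branch is a driven process, with $\xi_t=\mathbf{1}_{x\in A_t}$. A driven process need not be Markov. However, after a stopping time and conditionally on the past, it is again a driven process. All of our bounds are uniform in $\xi$, so we may restart at stopping times. The open process is reversible with respect to $\mu$ and $m$, and its Dirichlet form is at least that of FA-1f on $S$.

\begin{lemma}[Domination]\label{LemDom}
Let $A$ be a driven process and let $A^\circ$ be the open process with the same initial law. For every nonnegative functional $\Phi$ of the path on $[0,t]$,
\[
\E\,\Phi(A)\le e^t\,\E\,\Phi(A^\circ).
\]
\end{lemma}

\begin{proof}
Let $R$ be the set of marked rings at $o$ in $[0,t]$. For $I\subset R$, let $A^I$ be the open process run with only the rings in $I$ at $o$. If $I$ is the set of rings that are legal for $A$, then $A=A^I$ on $[0,t]$. Hence $\Phi(A)\le\sum_{I\subset R}\Phi(A^I)$. The Poisson process $R$ is independent of the initial state and of the other clocks. By the formula for its factorial moments,
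\[
\E\sum_{I\subset R}\Phi(A^I)=\sum_{j\ge0}\frac{t^j}{j!}\,\E\big[\Phi(A^\circ)\bigm||R|=j\big]=e^t\,\E\,\Phi(A^\circ).\qedhere
\]
\end{proof}

\begin{lemma}[Cost of ending in a given set]\label{LemFK}
For finite $B,B'\subset S$, every driven process started at $B$ satisfies
\[
\E\Big[\exp\Big(c_0\int_0^t|A_s|\,ds\Big)\mathbf{1}_{A_t=B'}\Big]\le e^t\lambda^{(|B'|-|B|)/2}.
\]
\end{lemma}

\begin{proof}
Kill the open process when it leaves a finite family of sets containing $B$ and $B'$. Let $M$ be the killed generator plus the potential $c_0|A|$. This matrix is self-adjoint on $\ell^2(m)$, and it is nonpositive by Lemma \ref{LemFunc}(i). Therefore
\[
m(B)\,e^{tM}(B,B')=\langle\mathbf{1}_B,e^{tM}\mathbf{1}_{B'}\rangle_m\le\sqrt{m(B)m(B')}.
\]
Apply the Feynman--Kac formula and let the family increase to all finite sets. This gives the bound for the open process without the factor $e^t$. Lemma \ref{LemDom} finishes the proof.
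\end{proof}

\section{Occupation Times of Small Configurations}\label{SecOcc}

The goal of this section is the following estimate.

\begin{prop}[Growth in a branch]\label{PropGrow}
There is $\beta>0$ with the following property. For every $K$ there is $T\ge1$ such that every driven process started at $\{o\}$ satisfies
\[
\frac1T\int_0^T\P[|A_t|>K]\,dt\ge\beta.
\]
\end{prop}

It is essential that $\beta$ does not depend on $K$.

\subsection{The process on the whole tree}

\begin{lemma}\label{LemFree}
For FA-1f on $\T$ and every integer $K\ge 0$,
\[
a_K(T):=\sup_{0<|A|<\infty}\frac1T\int_0^T\P_A[|A_t|\le K]\,dt\longrightarrow0\qquad\text{as }T\to\infty.
\]
\end{lemma}

\begin{proof}
Call an orbit of finite nonempty sets under $\operatorname{Aut}(\T)$ a \emph{shape}. The shape of $A_t$ is an irreducible, non-explosive Markov chain. We first show that it is not positive recurrent.

Fix a vertex $v$. For a shape $a$ whose sets have $|a|$ points, let $N(a)=|a|^{-1}\#\{A\in a:v\in A\}$. Let $n(a,b)$ be the number of legal flips that turn a given set of shape $a$ into a set of shape $b$. Suppose that $|b|=|a|+1$, and consider all pairs $(A,x)$ with $A\in a$, $A\cup\{x\}\in b$ and $c_x(A)=1$. For each pair, send mass $1/|a|$ from every point of $A$ to $x$. The mass transport principle on $\T$ \cite[Chapter 8]{LP16} says that $v$ sends and receives the same mass. So $N(a)n(a,b)$ equals the number of pairs with $x=v$. Sending instead mass $1/|b|$ from every point of $A\cup\{x\}$ shows that $N(b)n(b,a)$ equals the same number.

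The jump rates between $a$ and $b$ are $q\,n(a,b)$ and $p\,n(b,a)$, so $\lambda^{|a|}N(a)$ is a reversible measure. It is infinite, since there are infinitely many two-point shapes. Hence the chain is not positive recurrent. There are only finitely many shapes of diameter at most $D$. Restarting at the first visit to one of them, we conclude that for every $D$,
\begin{equation}\label{EqDiam}
\sup_{0<|A|<\infty}\frac1T\int_0^T\P_A[\operatorname{diam}A_t\le D]\,dt\longrightarrow0.
\end{equation}

We now use induction on $K$, starting from $a_0\equiv0$. Given $\epsilon>0$, choose $T_0$ with $a_{K-1}(T_0)\le\epsilon$, and then $r$ with $K\theta(r,T_0)\le\epsilon$. Let
\[
\mathcal{S}=\{A:|A|\le K,\ \operatorname{diam}A>2rK\}.
\]
Every $A\in\mathcal{S}$ is the union of two nonempty sets at distance more than $2r$. Unless a chain of length $r$ starts in $A$, the process on $[0,T_0]$ is the disjoint union of the processes started from these two sets. In that case, $|A_t|\le K$ forces the first of them to have at most $K-1$ points. So, from $A\in\mathcal{S}$, the expected time spent in $\mathcal{S}$ during $[0,T_0]$ is at most $2\epsilon T_0$.

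By restarting at the first visit to $\mathcal{S}$, the same bound holds from any initial set and on any interval of length $T_0$. Together with \eqref{EqDiam} for $D=2rK$, this gives $\limsup_Ta_K(T)\le2\epsilon$.
\end{proof}

\subsection{The driven process}

\begin{lemma}[Deep configurations are rarely small]\label{LemDeep}
For all $K$ and $\epsilon>0$ there are $T_0$ and $\ell_0$ with the following property. For $\ell\ge\ell_0$, every driven process started from a finite set spends expected time at most $\epsilon T_0$ during $[0,T_0]$ in
\[
\mathcal{S}_{K,\ell}=\{A:|A|\le K,\ \dep(A)\ge\ell\}.
\]
\end{lemma}

\begin{proof}
Choose $T_0$ with $a_K(T_0)\le\epsilon/2$ and $r$ with $(K+1)\theta(r,T_0)\le\epsilon/2$. Set $\ell_0=2rK+1$. By restarting, we may assume that $A_0\in\mathcal{S}_{K,\ell}$. The set $A_0\cup\{o\}$ has at most $K+1$ points and diameter greater than $2rK$. So some nonempty $A'\subset A_0\setminus\{o\}$ is at distance more than $2r$ from the rest of $A_0\cup\{o\}$. Unless a chain of length $r$ starts in $A_0\cup\{o\}$, the set $A_t$ contains, for all $t\le T_0$, the FA-1f process on $\T$ started from $A'$. The claim follows from the choice of $T_0$ and $r$.
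\end{proof}

\begin{lemma}[Escape from the root]\label{LemEscape}
For every $\ell\ge1$ there is $\eta(\ell)>0$ such that every driven process started from a nonempty set of depth less than $\ell$ satisfies
\[
\P[\dep(A_t)\ge\ell\text{ for all }t\ge1]\ge\eta(\ell).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{LemDeep} with $K=\lceil4/c_0\rceil$ and $\epsilon=\frac18$. The claim becomes stronger as $\ell$ grows, so we may assume that $\ell\ge\ell_0$.

First start the process from a single vertex $y$ of depth $L\ge\ell$, and let $\tau=\inf\{t:\dep(A_t)<\ell\}$. Constants in this proof may depend on $\ell$ and $T_0$, but not on $L$. Let $X_i\in[0,1]$ be the fraction of the interval $[(i-1)T_0,iT_0]$ spent in $\mathcal{S}_{K,\ell}$. By Lemma \ref{LemDeep},
\[
\E[e^{X_i}\mid\mathcal{F}_{(i-1)T_0}]\le1+\tfrac{e-1}{8}\le e^{1/4},
\]
and so $\P[X_1+\dots+X_j\ge j/2]\le e^{-j/4}$. For $j\ge1$, define
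\[
\mathcal{A}_j=\{jT_0\le\tau<(j+1)T_0\}\cap\{X_1+\dots+X_j<j/2\}\in\mathcal{F}_\tau.
\]
On $\mathcal{A}_j$ we have $|A_s|>K$ for at least half of $[0,jT_0]$, so that $c_0\int_0^{jT_0}|A_s|\,ds\ge2jT_0$.

Given $\mathcal{F}_\tau$, with probability at least $c$ no vertex of depth at most $\ell$ rings in $(\tau,\tau+T_0]$. When this happens on $\mathcal{A}_j$, the set $A_{(j+1)T_0}$ equals $A_\tau$, which is one of the finitely many sets of depth less than $\ell$. Summing Lemma \ref{LemFK} over these sets gives
\[
c\,e^{2jT_0}\,\P[\mathcal{A}_j]\le Ce^{(j+1)T_0}.
\]
Hence $\P[jT_0\le\tau<(j+1)T_0]\le e^{-j/4}+Ce^{-jT_0}$. We can therefore choose $J$, independent of $L$, with $\P[JT_0\le\tau<\infty]\le\frac14$.

If no chain of length $r$ in $[0,JT_0]$ starts at $y$ or $o$, and $L>2r+\ell$, then an infection remains within distance $r$ of $y$ until time $JT_0$. By \eqref{EqSpeed}, we can fix $L$ so that $\P[\tau<JT_0]\le\frac14$. Then $\P[\tau=\infty]\ge\frac12$.

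Now start from a nonempty set of depth less than $\ell$. There is a sequence of flips leading to $\{y\}$ that are legal for every $\xi$: infect all vertices of depth at most $L$, and then heal all but $y$ in order of decreasing distance from $y$. With probability at least some $c(\ell,L)>0$, the rings during $[0,1]$ at depth at most $L+1$ are exactly those prescribed by this sequence. Restart at time $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropGrow}]
Let $\beta=\eta(1)/2$, so that $\P[A_t\ne\emptyset]\ge2\beta$ for $t\ge1$. Given $K$, take $T_0$ and $\ell=\ell_0$ from Lemma \ref{LemDeep} with $\epsilon=\beta/2$. By Lemma \ref{LemEscape}, whenever the process is nonempty with depth less than $\ell$, it has conditional probability at least $\eta(\ell)$ of leaving this family of sets for good within unit time. The expected total time spent in the family is thus at most $1/\eta(\ell)$. If $T$ is a multiple of $T_0$, it follows that
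\[
\int_0^T\P[|A_t|>K]\,dt\ge2\beta(T-1)-\frac1{\eta(\ell)}-\frac{\beta T}2.
\]
This is at least $\beta T$ when $T$ is large.
\end{proof}

\section{Drift Condition for $|A_t|$}\label{SecDrift}

In this section $G$ is any $k$-regular graph, finite or infinite, and $B(x,r)$ is the ball of radius $r$ around $x$.

\begin{defn}
A vertex $x\in A$ is \emph{$r$-exposed} in $A$ if $B(x,2r)$ induces a tree and some component of $B(x,2r)\setminus\{x\}$ contains no point of $A$. Let $\operatorname{Ex}_r(A)$ be the number of $r$-exposed vertices.
\end{defn}

\begin{lemma}[Exposed vertices multiply]\label{LemExposed}
There are $T\ge1$ and $r\ge 1$, depending only on $k$ and $q$, such that for every finite $A$,
\[
\frac1T\int_0^T\E_A|A_t|\,dt\ge32\operatorname{Ex}_r(A).
\]
\end{lemma}

\begin{proof}
Let $c_1=e^{-1}(1-e^{-q})$ and $K=\lceil128/(c_1\beta)\rceil$. Let $T'$ be the time given by Proposition \ref{PropGrow} for this $K$, and set $T=T'+1$. Choose $r$ with $(k^{r+1}+1)\theta(r,T)\le c_1\beta/4$.

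For each exposed $x$, choose a component $U_x$ of $B(x,2r)\setminus\{x\}$ that misses $A$, and let $W_x=U_x\cap B(x,r)$. These sets are disjoint. Indeed, suppose that $y\in W_x\cap W_{x'}$ with $x\ne x'$. The geodesic from $x'$ to $y$ lies in $B(x,2r)$, and $x'\notin U_x$, so this geodesic passes through $x$. But then $x\in U_{x'}$, which is impossible.

It remains to show that the time average of $\E|A_t\cap W_x|$ is at least $32$. Identify $U_x$ with the top $2r$ levels of a branch $S$. Let $(Y_t)$ be the driven process on $S$ with $Y_0=\emptyset$ and $\xi_t=\mathbf{1}_{x\in A_t}$, using the clocks of $G$ on $U_x$ and independent clocks elsewhere. Up to time $T$, we have $Y_t\subset W_x$ unless a chain of length $r$ starts at $o$. The two processes agree on $W_x$ unless a chain of length $r$ ends in $W_x$. So, outside an event of probability at most $c_1\beta/4$,
\[
A_t\cap W_x=Y_t\qquad\text{for all }t\le T.
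\]
With probability $c_1$, the vertex $x$ does not ring in $[0,1]$ while $o$ has an infecting ring. Thus $Y$ visits $\{o\}$ by time $1$ with probability at least $c_1$. Restarting there and using Proposition \ref{PropGrow},
\[
\frac1T\int_0^T\E|A_t\cap W_x|\,dt\ge K\Big(\frac{c_1\beta T'}{T}-\frac{c_1\beta}4\Big)\ge\frac{Kc_1\beta}4\ge32.\qedhere
\]
\end{proof}

We fix these values of $T$ and $r$ until the end of Section \ref{SecProof}.

\begin{proof}[Proof of Theorem \ref{ThmWeak}(i)]
Let $A\subset\T$ be finite, and consider the smallest subtree containing it. The leaves of this subtree belong to $A$, and they outnumber its vertices of degree $k$. Every point of $A$ of degree less than $k$ in the subtree is exposed, so $\operatorname{Ex}_r(A)\ge|A|/2$.

Let $M(t)=\E|A_t|$. By Lemma \ref{LemExposed}, for every $t$ there is $u\le T$ with $M(t+u)\ge16M(t)$. Also $M(t+u)\ge e^{-u}M(t)$ for all $u$, since a vertex that does not ring stays infected. As $M$ is locally bounded, iterating gives $M(t)\ge e^{-T}16^{t/T-1}$.
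\end{proof}

For a finite graph, let $b(G)$ be the number of vertices $x$ such that $B(x,2r)$ does not induce a tree. Let $e(W)$ be the number of edges inside $W\subset V$. Call a $k$-regular graph on $n$ vertices \emph{$\delta_0$-sparse} if
\[
e(W)\le\Big(1+\frac1{24rk}\Big)|W|\qquad\text{whenever }|W|\le3rk\,\delta_0n.
\]

\begin{prop}[Drift condition]\label{PropDrift}
If $G$ is $\delta_0$-sparse and $|A|\le\delta_0n$, then
\[
\frac1T\int_0^T\E_A|A_t|\,dt\ge8|A|-32\,b(G).
\]
\end{prop}

\begin{proof}
Call $x\in A$ \emph{surrounded} if $B(x,2r)$ induces a tree but $x$ is not exposed. Let $s$ be the number of surrounded vertices. Join each of them to a point of $A$ in each of its $k$ directions by a path of length at most $2r$. Let $W$ be the union of $A$ and these paths, so that $|W|\le3rk|A|$.

In the subgraph induced by $W$, surrounded vertices have degree $k\ge3$, and vertices of $W\setminus A$ have degree at least $2$. Summing the degree minus two over $W$,
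\[
s-2(|A|-s)\le2\big(e(W)-|W|\big)\le|A|/4.
\]
Thus $s\le\frac34|A|$, and $\operatorname{Ex}_r(A)\ge\frac14|A|-b(G)$. Apply Lemma \ref{LemExposed}.
\end{proof}

\section{Proofs of Theorems \ref{ThmQuench} and \ref{ThmMix}}\label{SecProof}

We use three standard facts about the uniformly random $k$-regular graph on $n$ vertices.
\begin{enumerate}
\item[(R1)] For every $R$, the number of cycles of length at most $R$ is tight as $n\to\infty$ \cite{Bol80}.
\item[(R2)] There is $\kappa_1>0$ such that, with probability tending to one, the graph Laplacian has spectral gap at least $\kappa_1$ \cite[Section 7]{HLW06}.
\item[(R3)] For every $\epsilon>0$ there is $\delta>0$ such that, with probability tending to one, every $W$ with $|W|\le\delta n$ has at least $(k-2-2\epsilon)|W|$ boundary edges \cite[Section 4.6]{HLW06}. Equivalently, $e(W)\le(1+\epsilon)|W|$.
\end{enumerate}
By (R3), we can fix $\delta_0>0$ so that the graph is $\delta_0$-sparse with probability tending to one.

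On a graph with the property in (R2), let $f_t$ be the density of the law of $A_t$ with respect to $\mu$, and let $H(t)=\Ent_\mu(f_t)$. Then $H(t)\le Cn$, and $H'(t)\le-4\cE_\mu(\sqrt{f_t})$ by \cite[Lemma 2.7]{DSC96}. Lemma \ref{LemFunc}(iii) and Gronwall's inequality give, for $s\le t$ and $0<\delta<1$,
\begin{equation}\label{EqEntropy}
H(t)\le Cn\,e^{-c\delta(t-s)}+Cn\int_s^te^{-c\delta(t-u)}\,\P[|A_u|<\delta n+1]\,du,
\end{equation}
with $c$ and $C$ independent of $\delta$.

\begin{proof}[Proof of Theorem \ref{ThmQuench}]
By (R1)--(R3), there is a deterministic sequence $(G_n)$ of $\delta_0$-sparse graphs with spectral gap at least $\kappa_1$, in which for every $R$ all but $o(n)$ of the balls of radius $R$ induce trees. Let $A^{(n)}$ be FA-1f on $G_n$ started from $\mu_{q_0}$, with relative entropy $H_n$. On $\T$, let $\rho(t)=\P[v\in A_t]$, which does not depend on $v$ and is continuous in $t$.

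By \eqref{EqSpeed}, the state of a vertex at time $t$ is determined by the initial states and clocks within distance $R$, up to an event whose probability tends to zero as $R\to\infty$, uniformly in $n$. Chebyshev's inequality then shows that for each $t$,
\begin{equation}\label{EqLLN}
|A^{(n)}_t|/n\longrightarrow\rho(t)\quad\text{in probability.}
\end{equation}

We first bound $\rho$ from below. Suppose that $\rho(t)<\delta_0$. Apply Proposition \ref{PropDrift} to $A^{(n)}_t$ and let $n\to\infty$. This gives
\begin{equation}\label{EqRho}
\frac1T\int_0^T\rho(t+u)\,du\ge8\rho(t).
\end{equation}
Let $a=\min(q_0,\delta_0/2)$, and suppose that $\rho(s)<a$. Let $t$ be the last time before $s$ at which $\rho(t)=a$. By \eqref{EqRho}, $\rho$ exceeds $a$ somewhere in $(t,t+T]$, and so $s<t+T$. Since $\rho(t+u)\ge e^{-u}\rho(t)$, we conclude that
\begin{equation}\label{EqInf}
\inf_{s\ge0}\rho(s)\ge e^{-T}a>0.
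\end{equation}

Next, fix $s\ge0$ and $\delta>0$ with $\rho(u)\ge2\delta$ for all $u\ge s$. By \eqref{EqLLN} and dominated convergence, the integral in \eqref{EqEntropy} tends to zero. Thus
\[
\limsup_{n\to\infty}H_n(t)/n\le Ce^{-c\delta(t-s)},\qquad t\ge s.
\]
Let $f$ depend only on a ball $\Lambda\subset\T$ of radius $R$, and let $h(t)$ be the relative entropy of $A_t\cap\Lambda$ with respect to the marginal of $\mu$. In $G_n$ we can choose at least $c_Rn$ disjoint balls of radius $R$ whose centres have tree neighbourhoods of radius tending to infinity. By \eqref{EqSpeed}, the laws of $A^{(n)}_t$ on these balls converge uniformly to the law of $A_t\cap\Lambda$. Relative entropy with respect to a product measure is superadditive, so $c_Rh(t)\le\limsup_nH_n(t)/n$. Pinsker's inequality now gives
\begin{equation}\label{EqFinal}
|\E f(A_t)-\mu(f)|\le C_R\|f\|_\infty\,e^{-c\delta(t-s)/2},\qquad t\ge s.
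\end{equation}

By \eqref{EqInf}, we may use \eqref{EqFinal} with $s=0$, and so $\rho(t)\to q$. We may then use it again with $\delta=q/4$ and $s$ large. This gives a rate that does not depend on $q_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMix}]
From a single infection, $\E|A_t|\le\sqrt n$ at time $t=\frac1{2k}\log n$, whereas $|A|/n\to q$ under $\pi$. This proves the lower bound.

For the upper bound, let $M=\lceil\sqrt{\log\log n}\,\rceil$. By (R1)--(R3), we may assume that $G$ is $\delta_0$-sparse, has spectral gap at least $\kappa_1$, and satisfies $8b(G)\le M$.

We begin with a variance bound. The Poincar\'e inequality for Poisson processes \cite[Chapter 18]{LP18} bounds the variance of a functional by the integrated mean square effect of one extra ring. An extra ring at $(x,s)$ has no effect unless $x$ has a neighbour in $A_s$. It then affects only vertices joined to $x$ by a chain in $(s,T]$. The number of such vertices is independent of the past, and has bounded second moment by \eqref{EqSpeed}. Hence $\operatorname{Var}_A|A_u|\le C|A|$ for $u\le T$.

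If $M\le|A|\le\delta_0n$, Proposition \ref{PropDrift} gives a time $u=u(A)\le T$ with $\E_A|A_u|\ge4|A|$. Necessarily $u\ge k^{-1}\log4$. By Chebyshev's inequality,
\begin{equation}\label{EqDouble}
\P_A[|A_u|\ge2|A|]\ge1-C/|A|.
\end{equation}

Let $n_0=\lfloor\delta_0n/2\rfloor$. From any smaller nonempty set, the process reaches size $M$ in unit time with probability at least $e^{-CM\log M}\ge(\log n)^{-1/2}$, by prescribing at most $M$ infecting rings. So it reaches size $M$ by time $\log n$ with probability $1-o(1)$. Now apply \eqref{EqDouble} repeatedly. The failure probabilities sum to at most $C/M$. Thus the size reaches $n_0$ by time $C\log n$ with probability $1-o(1)$. By the strong Markov property, it suffices to show that the process comes within $\frac15$ of $\pi$ in time $C\log n$ whenever $|A_0|\ge n_0$.

From any $A$ with $|A|\ge n_0$, there is a time $u\in[k^{-1}\log4,T]$ with $\P_A[|A_u|\ge n_0]\ge1-C/n$. If $|A|\le2n_0$, this is \eqref{EqDouble}. Otherwise take $u=\frac12$ and count the points of $A$ that do not ring. The same count shows that the size stays above $e^{-T}n_0/2$ during $[0,u]$ with probability at least $1-C/n$. Concatenating these steps, we find for $\delta=e^{-T}\delta_0/8$ that
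\[
\P[|A_t|<\delta n+1]\le C(1+t)/n.
\]
By \eqref{EqEntropy}, there is $t_1=O(\log n)$ with $H(t_1)\le C\log n$.

Let $\nu$ be the law of $A_{t_1}$ and let $g=d\nu/d\pi$. Since $\nu(\log g)\le H(t_1)$, Markov's inequality shows that $\nu$ gives mass at most $\frac1{10}$ to $\{\log g>10(H(t_1)+1)\}$. So $\nu$ is within $\frac1{10}$ of a distribution whose density is at most $n^C$. The spectral gap of FA-1f is bounded below \cite[Theorem 6.4]{CMRT09}, so that distribution comes within $o(1)$ of $\pi$ after a further time $C\log n$.
\end{proof}

\section{A Corrected Count at Low Density}\label{SecLow}

Let $\cH u(x)=\sum_{y\sim x}(u(x)-u(y))$ be the graph Laplacian, and let $\cL$ be the generator of FA-1f. Write $d_A(x)$ for the number of neighbours of $x$ in $A$. For $\varphi:V\to(0,\infty)$ and finite $A$, define
\[
U(A)=\sum_{x\in A}\frac{\varphi(x)}{1+d_A(x)},\qquad I(A)=\sum_{\substack{x\in A\\d_A(x)=0}}\varphi(x),\qquad N(A)=\sum_{\substack{x\in A\\d_A(x)\ge1}}\varphi(x).
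\]
When $\varphi\equiv1$, $U(A)$ is the expected number of infections that remain if only healing is allowed. This is the corrected number of components of \cite{PS17}.

\begin{lemma}[Contraction]\label{LemLyap}
Suppose that $\cH\varphi\ge a\varphi$ for some $0<a\le\Delta/2$, and that $q\le a/(16\Delta^2)$. Then $F=U+\frac a{8\Delta}N$ satisfies $\cL F\le-\frac{qa}4F$.
\end{lemma}

\begin{proof}
Note that $\sum_{y\sim x}\varphi(y)\le\Delta\varphi(x)$. Healing contributes nothing to $\cL U$. Indeed, if $x\in A$ and $d=d_A(x)\ge1$, then $x$ and its $d$ infected neighbours each heal at rate $p$, and
\[
-\frac1{1+d}+d\Big(\frac1d-\frac1{1+d}\Big)=0.
\]
Infecting a healthy vertex $y$ with $d_A(y)\ge1$ changes $U$ by at most
\[
\sum_{x\in A,\ x\sim y}\Big(\frac{\varphi(y)}2-\frac{\varphi(x)}{(1+d_A(x))(2+d_A(x))}\Big).
\]
Sum over $y$ and group the terms by $x$. An isolated $x$ contributes $-\frac12\cH\varphi(x)$, and any other $x$ contributes at most $\frac\Delta2\varphi(x)$. Therefore
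\[
\cL U\le-\tfrac{qa}2I+\tfrac{q\Delta}2N.
\]
Every non-isolated infection heals at rate $p$, and infecting $y$ increases $N$ by at most $\sum_{x\in A,\,x\sim y}(\varphi(x)+\varphi(y))$. Therefore
\[
\cL N\le-pN+2q\Delta(I+N).
\]
Let $\gamma=a/(8\Delta)$. The assumption on $q$ gives $p-2q\Delta\ge\frac12$, $q\Delta/2\le\gamma/4$ and $qa\le\gamma$. Combining the two bounds,
\[
\cL F\le-\tfrac{qa}4I-\tfrac\gamma4N\le-\tfrac{qa}4(I+N)\le-\tfrac{qa}4F.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmWeak}(ii)]
Let $a=\kappa/2$ and $\varphi=\int_0^\infty e^{at}e^{-t\cH}\mathbf{1}_x\,dt$. The integral converges in $\ell^2(V)$ because $\cH\ge\kappa$. The function $\varphi$ is positive and bounded, and $\cH\varphi=a\varphi+\mathbf{1}_x$. By Lemma \ref{LemLyap},
\[
\frac{\varphi(x)}{1+\Delta}\,\P[x\in A_t]\le\E F(A_t)\le e^{-q\kappa t/8}F(A_0).
\]
In particular, the total time that $x$ spends infected has finite mean. Each infection of $x$ lasts at least until its next ring, so the number of infections of $x$ also has finite mean. Hence $x$ is eventually healthy.
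\end{proof}

For a branch $S$, let $n_R=(k-1)^R$ be the number of vertices of depth $R$, and let $Z_R(A)$ be the fraction of them that lie in $A$.

\begin{lemma}[A branch remembers its initial state]\label{LemMemory}
There is $C$ such that the following hold for every driven process, every $R$ and every $t>0$.
\begin{enumerate}
\item[(i)] If $A_0=\emptyset$ and $q\le\kappa(\T)/(32k^2)$, then $\E Z_R(A_t)\le Cn_R^{-1/2}$.
\item[(ii)] If $A_0\sim\mu_q$, then $\frac1t\int_0^t\E|Z_R(A_s)-q|\,ds\le Cn_R^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\varphi=n_R^{-1/2}$ on the vertices of depth $R$. A direct computation gives $\cH\varphi\ge\kappa(\T)\varphi$ on the graph $S$. So Lemma \ref{LemLyap} applies on $S$ with $a=\kappa(\T)/2$. The driving adds flips at $o$ at rate at most one, and each of them changes $F$ by a bounded amount. Hence $\sup_t\E F(A_t)\le C$. Since $F\ge n_R^{1/2}Z_R/(1+k)$, the claim follows.

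(ii) Let $W=n_R^{1/2}|Z_R-q|$. Hoeffding's lemma gives $\mu(e^{\alpha W})\le2e^{\alpha^2/8}$ for all $\alpha>0$. Take $\alpha$ to be the constant of Lemma \ref{LemFunc}(ii) for $S$. For local $g$ with $\mu(g^2)=1$, the entropy inequality gives
\[
\mu(Wg^2)\le\alpha^{-1}\big(\Ent_\mu(g^2)+\log\mu(e^{\alpha W})\big)\le\cE_\mu(g)+C.
\]
Local functions form a core. So the generator of the open process plus $W$ is at most $C$ as a self-adjoint operator on $L^2(\mu)$. By the Feynman--Kac formula, $\E\exp\int_0^tW(A^\circ_s)\,ds\le e^{Ct}$. Lemma \ref{LemDom} and Jensen's inequality give $\E\int_0^tW(A_s)\,ds\le(C+1)t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmStat}]
Choose disjoint branches $S_1,S_2,\dots$ hanging from the vertices of a ray, and write $Z^i_R$ for the level densities in $S_i$. For $J\subset\mathbb{N}$, start the process from $\mu_q$ on $\bigcup_{i\in J}S_i$, with all other vertices healthy. Let $\nu_J$ be a weak limit point of the time averages of its law. The process is Feller on a compact space, so $\nu_J$ is stationary \cite[Chapter I]{Lig85}.

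By Lemma \ref{LemMemory}, $\nu_J(|Z^i_R-q\mathbf{1}_{i\in J}|)\le Cn_R^{-1/2}$, which is summable in $R$. Thus, $\nu_J$-almost surely,
\begin{equation}\label{EqEnds}
\lim_{R\to\infty}Z_R^i=q\,\mathbf{1}_{i\in J}\qquad\text{for all }i.
\end{equation}
The measures $\nu_J$ are therefore mutually singular.

Suppose that $J\neq\emptyset$ and that $\nu_J$ is reversible. Let $\Lambda$ be a ball. The nonempty subsets of $\Lambda$ are connected by flips that are legal because of an infection inside $\Lambda$. Detailed balance along these flips shows that $\nu_J$ and $\mu_q$ have the same marginal on $\Lambda$ after conditioning on $A\cap\Lambda\ne\emptyset$. Under both measures, this event has probability tending to one as $\Lambda$ grows. So $\nu_J=\mu_q$, and \eqref{EqEnds} forces $J=\mathbb{N}$. Hence $\nu_J$ is not reversible for any $J$ other than $\emptyset$ and $\mathbb{N}$.
\end{proof}

\section{Conclusion and future work}\label{SecConc}

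On regular trees, statement (a) of the Problem holds at every density, while (b) and (c) fail at low density. Our arguments use expansion throughout, and they do not address the conjectures on $\mathbb{Z}^d$. Three further questions remain.
\begin{itemize}
\item For $q>\frac12$, the computation in \cite[Section 4]{BCMRT13} shows that the distance from a vertex to the nearest infection is tight, which rules out local extinction. We do not know whether a single critical value separates this regime from that of Theorem \ref{ThmWeak}(ii), or whether (b) and (c) hold whenever local extinction fails.
\item We expect Theorem \ref{ThmQuench} to hold on every nonamenable transitive graph, and Theorem \ref{ThmMix} on every bounded-degree expander. The inequalities of Section \ref{SecForm} hold in that generality, but Lemma \ref{LemDom} needs regions attached to the rest of the graph by few edges.
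\item For models that require $j\ge2$ infected neighbours, a single infection cannot move, and Lemma \ref{LemComp} has no direct analogue. We have no results for these models.
\end{itemize}

\end{document}
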